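\documentclass[11pt]{article}

\usepackage{geometry}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand\E{\mathop{\mathbf{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\val}{\mathbf{val}}
\newcommand{\aval}{\overline{\mathbf{val}}}
\newcommand{\cost}{\mathbf{cost}}
\newcommand{\price}{\mathbf{price}}
\newcommand{\bits}{\{0,1\}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Undecidability of Perfect Parallel Repetition,\\ with a Maximal Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the rate at which the value of a classical game decays under parallel repetition. For every rational $\eps\in(0,1/2)$, we prove that no algorithm can distinguish two-player games whose $n$-fold repetition has value exactly $\eps^n$ for every $n$ from games whose $n$-fold repetition has value at least $(1-\eps)^n$ for all large $n$. In particular, the exponent of decay cannot be approximated within any constant factor. With four players, the latter holds even for answers of constant length.
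\end{abstract}

\section{Introduction}

We ask how much can be determined, from the description of a game, about how fast its value falls under parallel repetition.

A $k$-player game $G$ is given by a distribution $\mu$ on a finite product $\mathcal{X}_1\times\cdots\times\mathcal{X}_k$, finite answer sets $\mathcal{A}_1,\ldots,\mathcal{A}_k$, and a predicate $V$ on the questions and answers. A strategy is a tuple of maps $\mathcal{X}_i\to\mathcal{A}_i$, and $\val(G)$ is the largest probability with which a strategy satisfies $V$. In the repeated game $G^{\otimes n}$, the verifier draws $n$ independent tuples from $\mu$. Each player sees all $n$ of its own questions before answering, and $V$ must hold in every coordinate. Strategies can be played side by side, so $\val(G^{\otimes(m+n)})\ge\val(G^{\otimes m})\val(G^{\otimes n})$.

Fortnow~\cite{For89} and Feige~\cite{Fei91} found games with $\val(G^{\otimes 2})>\val(G)^2$. Raz~\cite{Raz98} proved that the decay is nevertheless exponential for two players. In Holenstein's form~\cite{Hol09}, a game with value $1-\eps$ and $s$-bit answers has $\val(G^{\otimes n})\le\exp(-\Omega(\eps^3n/s))$. Rao~\cite{Rao11} removed the dependence on $s$ for projection games, while Feige and Verbitsky~\cite{FV02} showed that it cannot be removed in general.

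For $k\ge3$, Verbitsky~\cite{Ver96} showed that $\val(G^{\otimes n})\to0$ whenever $\val(G)<1$. Exponential decay was proved for connected games by Dinur, Harsha, Venkat, and Yuen~\cite{DHVY17}, for projection games by Bhangale, Braverman, Khot, Liu, and Minzer~\cite{BBKLM24}, and for XOR games by Braverman and Minzer~\cite{BM26}. It was recently proved for all games by Gemini~\cite{Gem26}; see Mittal's exposition~\cite{Mit26}.

These results leave open the true exponent of a given game. Feige and Lov\'asz~\cite{FL92} bounded it using a semidefinite relaxation. Multiplicative relaxations describe it well for unique games and two-player projection games~\cite{BHHRRS08,DS14}, and Ambainis~\cite{Amb26} recently used one to determine it exactly for the CHSH game. One may hope for a parameter of general games that predicts the exponent at least up to a constant factor. We show that no computable parameter does so. We use the following terms.

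\begin{definition}
The \emph{asymptotic value} of $G$ is $\aval(G)=\lim_n\val(G^{\otimes n})^{1/n}=\sup_n\val(G^{\otimes n})^{1/n}$, and its \emph{decay rate} is $\log(1/\aval(G))$. The game has \emph{perfect parallel repetition} if $\val(G^{\otimes n})=\val(G)^n$ for all $n$. A two-player game is \emph{free} if $\mu$ is uniform on $\mathcal{X}_1\times\mathcal{X}_2$.
\end{definition}

Our main theorem says that perfect parallel repetition cannot be told apart from an almost complete failure of parallel repetition.

\begin{theorem}\label{thm:main}
Given a Turing machine $M$ and rationals $0<\alpha<\beta<1$, one can compute a free two-player game $G$ with $\val(G)=\alpha$ such that the following hold.
\begin{enumerate}
\item If $M$ does not halt, then $\val(G^{\otimes n})=\alpha^n$ for every $n\ge1$.
\item If $M$ halts, then $\aval(G)>\beta$, and so $\val(G^{\otimes n})\ge\beta^n$ for all large $n$.
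\end{enumerate}
\end{theorem}

Thus no algorithm approximates the decay rate within a constant factor, or the asymptotic value within an additive constant smaller than $1/2$. Entangled games exhibit a gap of this kind by $\mathsf{MIP}^*=\mathsf{RE}$~\cite{JNVWY20}. Here the players are classical, and the unbounded resource is the number of repetitions. Two further consequences hold for all such $\alpha$ and $\beta$.
\begin{itemize}
\item Every upper bound on $\aval$ that an algorithm can approximate from above is at least $\beta$ on some game with $\aval(G)=\alpha$. Otherwise the non-halting machines could be enumerated. This covers any computable hierarchy of relaxations, as well as iterated Cauchy--Schwarz arguments such as those of~\cite{BM26,Mit26}.
\item For every computable $f$, some game $G$ has $\val(G^{\otimes n})=\alpha^n$ for all $n\le f(\mathrm{size}(G))$, and yet $\aval(G)>\beta$. Otherwise checking these $n$ would decide halting.
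\end{itemize}

The games in Theorem~\ref{thm:main} have long answers, as Raz's theorem requires. With four players, short answers suffice.

\begin{theorem}\label{thm:four}
There are absolute constants $a_0$ and $\gamma_0>0$ with the following property. Given $M$ and a rational $\beta<1$, one can compute a four-player game $G$, with at most $a_0$ answers per player, such that $\aval(G)\le1-\gamma_0$ if $M$ does not halt, and $\aval(G)>\beta$ if $M$ halts.
\end{theorem}

It was known that for four players the decay rate is not controlled by the value and the answer length~\cite{Gem26}. Theorem~\ref{thm:four} shows that no computable parameter determines it up to a constant factor, even for bounded answers.

In a projection game~\cite{BBKLM24}, the verifier maps each answer into a common set, in a way that depends on the questions, and accepts iff all the images agree. A unique game is a two-player projection game in which these maps are bijections. Rao's theorem rules out the gap of Theorem~\ref{thm:main} for unique games, but a weaker gap survives.

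\begin{theorem}\label{thm:unique}
No algorithm approximates the asymptotic value of free unique games within any constant factor. The same holds for $k$-player projection games, for every $k\ge2$.
\end{theorem}

Our source of undecidability is the theorem on subgroup tests of Bowen, Chapman, Lubotzky, and Vidick~\cite{BCLV24} and Bowen, Chapman, and Vidick~\cite{BCV25}, which we use as a black box. Our reductions are computable but far from efficient. The closest earlier work proves that quantum capacity~\cite{QC26} and Gaussian network capacity~\cite{GN26} are uncomputable. In~\cite{QC26}, the coordinates of a block serve as the points of a finite action, and a matching between coordinates is detected by predicting one row of bits from random subsets of another. Section~\ref{sec:base} uses the same idea. It also uses a Fourier argument based on a random four-coloring, and one of this kind appears in~\cite{GN26}. The main new steps are the amplification of a tiny entropy gap to an arbitrary ratio, and the realization of sums of entropies as decay rates of games.

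\subsection{Proof outline}

We go through an intermediate problem that we call a \emph{sharing system}. A single player receives $n$ random inputs. In each coordinate she writes strings into several \emph{registers}, subject to a local constraint. She pays a weighted sum of the entropies of the registers, each taken over all $n$ coordinates. She can save by placing the same string in many coordinates. The proof has three steps.

\paragraph{From subgroup tests to sharing systems.} We design a system in which the cheap solutions consist of permuted copies of the input vectors. If the cost is close to a certain minimum, then revealing a random subset $T$ of one vector reveals a subset $T'$ of another. We show that $T'$ is close to $\pi^{-1}(T)$ for a permutation $\pi$ of $[n]$, and that these permutations form an action that nearly passes the subgroup test. So the cost per coordinate is at most $1$ if $M$ halts, and at least some $\rho>1$ otherwise.

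\paragraph{Amplifying the gap.} Taking a power of a game multiplies both decay rates by the same number, so it does not improve their ratio. Instead we compose systems. Rather than paying for a register, the player hashes its strings and uses them as inputs to a second system. An honest player solves the second system only once for each shared string. For a dishonest player, entropy in the register turns into fresh random inputs. The ratios therefore multiply.

\paragraph{From sharing systems to games.} For each string that Alice writes, Bob must give a list containing a question of his own. The string and the list must be adjacent in a random graph. This is modeled on the game of Feige and Verbitsky~\cite{FV02}. When Alice repeats a string, Bob can repeat his list, and the players pay for adjacency only once. Conversely, we show that any strategy pays in proportion to the entropy of the register. Giving Bob's questions very different lengths in different registers makes these payments add up.

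\paragraph{Putting everything together.} After scaling the weights, we obtain a game whose asymptotic value is close to $1$ or close to $0$. We then let the players jointly give up on a coordinate, which wins it with probability $\alpha$. If $M$ does not halt, the Cauchy--Schwarz inequality shows that giving up everywhere is exactly optimal.

\section{Preliminaries}

Logarithms are in base two. We write $H$ for entropy, $I$ for mutual information, and $h_2$ for the binary entropy function. In a two-player game, Alice and Bob receive $x$ and $y$ and answer $a$ and $b$. Shared or private randomness does not increase the value of a game. For $u\in\bits^n$ and $T\subseteq[n]$, the string $u|_T\in\{0,1,*\}^n$ is $u$ with the entries outside $T$ replaced by $*$. Note that it determines $T$.

\subsection{Entropy and Fourier analysis}

The first fact follows from Fano's inequality in each coordinate. The second is Marton's transportation inequality~\cite{Mar86}.

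\begin{fact}\label{fact:fano}
If random strings $Y,Y'\in\Sigma^n$ have expected Hamming distance at most $\delta n$, then $H(Y\mid Y')\le(2\sqrt\delta+\delta\log|\Sigma|)n$.
\end{fact}

\begin{fact}\label{fact:marton}
If $Y\in\Sigma^n$ has $H(Y)=n\log|\Sigma|-\Delta$, then $Y$ can be coupled with a uniform string so that their expected Hamming distance is at most $\sqrt{n\Delta}$.
\end{fact}

We also need a version of the Friedgut--Kalai--Naor theorem~\cite{FKN02}, close to that of~\cite{ADFS04}.

\begin{lemma}\label{lemma:dictator}
Let $T\subseteq[n]$ contain each element independently with probability $1/4$, and let $\xi\in\bits$ be jointly distributed with $T$. Let $(T^1,\ldots,T^4)$ be a uniformly random ordered partition of $[n]$. Given the partition, sample $\xi_1,\ldots,\xi_4$ independently, with $\xi_a$ drawn from the law of $\xi$ given $T=T^a$. Put $\tau=\E[(\xi_1+\cdots+\xi_4-1)^2]$. Then $\Pr[\xi\ne\mathbf 1_{i\in T}]=O(\sqrt\tau)$ for some $i\in[n]$.
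\end{lemma}
\begin{proof}
See the appendix.
\end{proof}

\subsection{Subgroup tests}

Let $F$ be the free group on a finite set $S$, and let $S^{\pm}=S\cup S^{-1}$. A \emph{test} consists of a finite set $K\subseteq F$ and a family $\mathcal D$ of subsets of $K$. In an action of $F$, a point $j$ is \emph{good} if $\{w\in K: wj=j\}\in\mathcal D$, and \emph{bad} otherwise.

\begin{theorem}[\cite{BCLV24,BCV25}]\label{thm:sofic}
Given a Turing machine $M$, one can compute a test and a rational $\lambda>0$ with the following properties. If $M$ halts, then $F$ has an action on a nonempty finite set with no bad points. Otherwise, in every action on a nonempty finite set, at least a $\lambda$ fraction of the points are bad.
\end{theorem}

This is the reduction from halting to tailored games in~\cite{BCV25}, followed by the reduction from tailored games to subgroup tests in~\cite{BCLV24}. A test there is a distribution over finitely many such pairs $(K,\mathcal D)$, and we take the conjunction of those in its support.

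By enlarging $K$, we assume that it is a ball of radius at least $1$ around the identity. We also assume that some member of $\mathcal D$ contains $1$. For this we may add the set $\{1,s\}$ for some $s\in S$, which creates no good points because it is not closed under inverses.

\subsection{Sharing systems}

\begin{definition}[Sharing system]
A sharing system $\Pi$ consists of a finite set $\Omega$ of \emph{states}, a surjective \emph{input map} $x:\Omega\to\bits^\ell$, and finitely many \emph{registers}. Register $i$ has a rational weight $c_i>0$ and $r_i$ \emph{slots}, which are maps $z_{i,\sigma}:\Omega\to\bits^b$ for $\sigma\in[r_i]$. We put $\|\Pi\|=\sum_ic_ir_i$.
\end{definition}

For $\omega\in\Omega^n$, let $X(\omega)=(x(\omega_j))_j$ and $Z_i(\omega)=(z_{i,\sigma}(\omega_j))_{j,\sigma}$. The $r_in$ pairs $(j,\sigma)$ are the \emph{positions} of register $i$. Honest solutions are measured by counting, and arbitrary ones by entropy.

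\begin{definition}[Price]
A \emph{scheme} of length $n$ consists of a map $f:(\bits^\ell)^n\to\Omega^n$ and, for each $i$, a partition of the positions of register $i$ into $N_i$ \emph{classes}. For every input $u$, we require that $X(f(u))=u$ and that $Z_i(f(u))$ is constant on each class. The price of the scheme is $\frac1n\sum_ic_iN_i$, and $\price(\Pi)$ is the infimum over all schemes.
\end{definition}

\begin{definition}[Soundness]
For a random $W\in\Omega^n$, let $\cost(W)=\sum_ic_iH(Z_i(W))/b$. We call $\Pi$ \emph{$(\rho,\Lambda)$-sound} if, for every $n\ge1$ and every random $W\in\Omega^n$,
$$\cost(W)\ge\rho n-\Lambda\left(n-\frac{H(X(W))}{\ell}\right).$$
\end{definition}

Multiplying all weights by a constant multiplies the price, $\rho$, and $\Lambda$ by that constant.

\section{Proof of Theorem~\ref{thm:main}}

The three steps of the outline are Lemmas~\ref{lemma:base}, \ref{lemma:amplify}, and~\ref{lemma:game}.

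\subsection{From subgroup tests to sharing systems}\label{sec:base}

\begin{lemma}\label{lemma:base}
Given $M$, one can compute a sharing system $\Pi$ and rationals $\rho>1$ and $\Lambda>0$ such that $\price(\Pi)\le1$ if $M$ halts, and $\Pi$ is $(\rho,\Lambda)$-sound otherwise.
\end{lemma}

Fix the test from Theorem~\ref{thm:sofic}. In this subsection, all implied constants are computable from the test, and bits are added modulo $2$.

\paragraph{States.} Let $y$ range over the four names $t_1,t_2,p,u$. A state consists of
\begin{itemize}
\item a bit $y^w$ for each name $y$ and each $w\in K$;
\item bits $g_{y,w}$ and $g'_{y,w}$ for each name $y$ and each $w\in K\setminus\{1\}$;
\item a color $\chi^w\in\bits^{|K|}$ for each $w\in K$.
\end{itemize}
We write $y$ for $y^1$, and $t^w$ for $(t_1^w,t_2^w)$. The set $\{w\in K:\chi^w=\chi^1\}$ must belong to $\mathcal D$, and $u^w=u$ must hold for each $w$ in this set. The input consists of the four bits $y$ and all the bits $g_{y,w}$. The input map is surjective because some member of $\mathcal D$ contains $1$.

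\paragraph{Registers.} Every slot is a single bit. There are three kinds of registers.
\begin{enumerate}
\item For each of the $q=4(|K|-1)$ pairs $(y,w)$ with $w\ne1$, there are three \emph{copy registers} of weight $1$. Writing $g,g'$ for $g_{y,w},g'_{y,w}$, their slots are
$$R_1=(y,\;y^w),\qquad R_2=(g',\;g),\qquad R_3=(y+g',\;y^w+g).$$
\item There is one \emph{color register} of weight $1$, whose slots are all the bits of all the colors.
\item For each $w\in K$ and $s\in S^\pm$ with $ws\in K$, and each Boolean function $\psi$ on $\bits^{3+|K|}$, there is a \emph{transport register} with slots
$$\big(\psi(t,u^w,\chi^w)+p,\;\;\psi(t^s,u^{ws},\chi^{ws})+p^s\big).$$
These $m$ registers have a common weight $\zeta>0$, which is chosen below.
\end{enumerate}
Let $P=3q+\zeta m$. At the end we will divide all weights by $P$.

\begin{claim}\label{claim:complete}
If $M$ halts, then the price of this system is at most $P$.
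\end{claim}
\begin{proof}
Take an action on $[n]$ with no bad points. By taking disjoint copies, we can make $n$ arbitrarily large. Greedily choose a coloring $\chi$ of $[n]$ such that $\chi(wj)\ne\chi(j)$ whenever $w\in K$ and $wj\ne j$. Given the inputs, set
$$y^w_j=y_{wj},\qquad (g'_{y,w})_j=(g_{y,w})_{w^{-1}j},\qquad\chi^w_j=\chi(wj).$$
These are valid states. In a copy register, the second slot at $j$ equals the first slot at $wj$. In a transport register, the second slot at $j$ equals the first slot at $sj$. So each of these registers needs $n$ classes. The colors do not depend on the input, so the color register needs at most two classes. The price of this scheme is at most $P+2/n$.
\end{proof}

\subsubsection{Entropies of the registers}

Now let $W\in\Omega^n$ be any random variable. From here on, $y^w$, $\chi^w$, and so on denote the corresponding vectors of length $n$, and $\chi$ denotes all the colors together. Let $\Delta=\ell n-H(X(W))$. Any $a$ of the input vectors have joint entropy at least $an-\Delta$.

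Fix a pair $(y,w)$. Any two of $R_1,R_2,R_3$ determine $(y,g)$, so their entropies sum to at least $2n-\Delta$. Hence
$$D_{y,w}:=H(R_1)+H(R_2)+H(R_3)-3n+2\Delta\ge\Delta/2,$$
and each $H(R_a)$ is at most $n+D_{y,w}$. Put $D=H(\chi)+\sum_{y,w}D_{y,w}$. Then $\Delta$, $H(\chi)$, and all the $D_{y,w}$ are $O(D)$.

\begin{claim}\label{claim:copy}
For each name $y$ and each $w\in K$, we have $H(y^w\mid y)+H(y\mid y^w)=O(D)$ and $H(y^w)\ge n-O(D)$.
\end{claim}
\begin{proof}
We may assume $w\ne1$. The bounds on $H(R_1)$ and $H(R_2)$ give $H(y^w\mid y)=O(D)$ and $H(g'\mid g)=O(D)$. Next,
$$H(y^w+g)\ge H(g\mid R_1)\ge H(y,g)-H(R_1)\ge n-O(D),$$
so $H(R_3\mid y^w+g)=O(D)$. Since $y=(y+g')+g'$, we get $H(y\mid y^w,g)=O(D)$. Therefore
$$H(y^w)\ge H(y,g)-H(g)-H(y\mid y^w,g)\ge n-O(D).$$
Finally, $H(y\mid y^w)=H(R_1)-H(y^w)=O(D)$.
\end{proof}

Let $U=(u^w,\chi^w)_{w\in K}$ and $\Xi=(U,(t^w)_{w\in K})$. By Claim~\ref{claim:copy}, $H(U\mid u)$ and $H(\Xi\mid u,t)$ are $O(D)$. As $t$, $u$, and $p$ are inputs, it follows that for every $w\in K$,
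\begin{equation}\label{eq:indep}
H(t^w\mid U)\ge2n-O(D),\qquad H(p^w\mid\Xi)\ge n-O(D).
\end{equation}

\begin{claim}\label{claim:transport}
Let $R=(A+p,\,A'+p^s)$ be a transport register, where $A$ and $A'$ are the two vectors of values of $\psi$. Then $H(R)\ge n-O(D)$, and both $H(A'\mid A)$ and $H(A\mid A')$ are at most $H(R)-n+O(D)$.
\end{claim}
\begin{proof}
Both $A$ and $A'$ are functions of $\Xi$. By~\eqref{eq:indep}, each half of $R$ has entropy at least $n-O(D)$. Moreover,
$$H(A'\mid A)\le I(p;\Xi)+H(A'\mid A,p)\le I(p;\Xi)+H(p^s\mid p)+H(R\mid A+p),$$
which is at most $H(R)-n+O(D)$. The other bound is symmetric.
\end{proof}

Let $C_0$ be a positive integer such that $H(R)\ge n-C_0D$ always holds in Claim~\ref{claim:transport}. It does not depend on $\zeta$, so we may set $\zeta=1/(2C_0m)$. Summing over the transport registers $R$, we have
\begin{equation}\label{eq:excess}
\cost(W)-Pn+2q\Delta=\frac D2+\zeta\sum_R\big(H(R)-n+C_0D\big),
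\end{equation}
and every term on the right is nonnegative.

\subsubsection{Extracting an action}

Suppose that~\eqref{eq:excess} is at most $\delta n$, where $0<\delta\le1$. Call a quantity \emph{negligible} if it is $O(\delta^cn)$ for a computable $c>0$. We write $\approx$ and $\lesssim$ for comparisons up to a negligible error. We say that $Y$ \emph{nearly determines} $Y'$ if $H(Y'\mid Y)$ is negligible. This relation is transitive. By Fact~\ref{fact:fano}, it holds between strings whose expected Hamming distance is negligible.

By~\eqref{eq:excess}, $D$ is negligible, and $A$ and $A'$ nearly determine each other in every transport register. Using~\eqref{eq:indep}, apply Fact~\ref{fact:marton} for each value of $U$. This couples $t$ with a uniform string $\tilde t$ that is independent of $U$ and at negligible expected distance from $t$. Define
$$T=\{j:\tilde t_j=11\},\qquad T_s=\{j:t^s_j=11\},\qquad C_w(c)=\{j:\chi^w_j=c\}.$$
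The set $T$ is independent of $U$, and contains each element independently with probability $1/4$. By~\eqref{eq:indep} and Fact~\ref{fact:marton}, $\E|T_s|\approx n/4$.

Any function of $(t_j,u^w_j,\chi^w_j)$ can be described by a bounded number of Boolean functions $\psi$. So, whenever $w,ws\in K$, the two members of each of the following pairs nearly determine each other:
\begin{enumerate}
\item[(a)] $T$ and $T_s$;
\item[(b)] $u^w|_T$ and $u^{ws}|_{T_s}$;
\item[(c)] $T\cap C_w(c)$ and $T_s\cap C_{ws}(c)$, for each color $c$.
\end{enumerate}

\begin{claim}\label{claim:perm}
For each $s\in S^\pm$, there is a permutation $\pi_s$ of $[n]$, depending only on $U$, such that $\E|T_s\mathbin{\triangle}\pi_s^{-1}(T)|$ is negligible.
\end{claim}
\begin{proof}
Let $(T^1,\ldots,T^4)$ be a uniform partition of $[n]$, independent of $U$. Given these, sample $B^1,\ldots,B^4$ independently, with $B^a$ drawn from the law of $T_s$ given $U$ and $T=T^a$. Each triple $(U,T^a,B^a)$ has the law of $(U,T,T_s)$. Let $B=\bigcup_aB^a$.

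Given the partition, we can reveal first the sets $B^a$, then $u^s|_B$, and then the strings $u|_{T^a}$. This determines $u$. By (a), and by (b) with $w=1$,
$$n\approx H(u)\le\sum_aH(B^a\mid T^a)+\E|B|+\sum_aH\big(u|_{T^a}\;\big|\;u^s|_{B^a}\big)\approx\E|B|.$$
Let $N_j$ be the number of sets $B^a$ that contain $j$. Then $\sum_j\Pr[N_j=0]\approx0$, and $\sum_j\E N_j=4\E|T_s|\approx n$. Hence $\sum_j\E|N_j-1|\approx0$, and so $\sum_j\E(N_j-1)^2\approx0$.

For each $j$ and each value of $U$, apply Lemma~\ref{lemma:dictator} to $\xi=\mathbf 1_{j\in T_s}$, and call the resulting index $\pi(j)$. By concavity, $\E|T_s\mathbin{\triangle}\pi^{-1}(T)|\approx0$. Thus $\pi^{-1}(T)$ nearly determines $T$, by (a). Given $U$, the set $\pi^{-1}(T)$ depends only on $T\cap\operatorname{im}\pi$, so
$$h_2(1/4)\cdot\E\big[n-|\operatorname{im}\pi|\big]\le H(T\mid\pi^{-1}(T),U)\approx0.$$
Changing $\pi$ at $n-|\operatorname{im}\pi|$ points turns it into a permutation $\pi_s$.
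\end{proof}

Let $\pi$ be a permutation that depends only on $U$. We say that $\pi$ \emph{links} $u^w$ to $u^{w'}$ if $u^w|_T$ nearly determines $u^{w'}|_{\pi^{-1}(T)}$. By (b) and Claim~\ref{claim:perm}, $\pi_s$ links $u^w$ to $u^{ws}$. The pair $(U,\pi^{-1}(T))$ has the same law as $(U,T)$, so links compose: if $\pi$ links $u^w$ to $u^{w'}$ and $\pi'$ links $u^{w'}$ to $u^{w''}$, then $\pi\pi'$ links $u^w$ to $u^{w''}$.

\begin{claim}\label{claim:fixed}
If $\pi$ links $u$ to $u^w$, then the expected number of $j$ with $\chi^w_j=\chi^1_j$ and $\pi(j)\ne j$ is negligible.
\end{claim}
\begin{proof}
Let $\Theta=\{j:\chi^w_j=\chi^1_j\}$ and $B=\pi^{-1}(T)\cup(T\cap\Theta)$. We have $H(\Theta)\approx0$, and $u^w=u$ on $\Theta$. Therefore $u|_T$ nearly determines $u^w|_B$, and
$$n\approx H(u^w\mid T)\lesssim H\big(u|_T\;\big|\;T\big)+H\big(u^w\;\big|\;u^w|_B\big)\le\frac n4+n-\E|B|.$$
On the other hand, $T$ is independent of $(\pi,\Theta)$, which gives
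$$\E|B|=\frac n4+\frac3{16}\E\big|\{j\in\Theta:\pi(j)\ne j\}\big|.$$
The claim follows by comparing the two.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:base}]
The permutation $\pi_s\pi_{s^{-1}}$ links $u$ to itself. By Claim~\ref{claim:fixed} with $w=1$, it moves a negligible number of points in expectation. So we may redefine $\pi_{s^{-1}}=\pi_s^{-1}$ for $s\in S$ and keep Claim~\ref{claim:perm}. The $\pi_s$ now define an action $w\mapsto\pi_w$ of $F$ on $[n]$, depending on $U$. Since $K$ is a ball, $\pi_w$ links $u$ to $u^w$ for every $w\in K$.

By (c), the set $\pi_s^{-1}(T)\cap C_{ws}(c)$ nearly determines $T\cap C_w(c)$. Given $U$, the former depends only on $T\cap\pi_s(C_{ws}(c))$. Hence
$$h_2(1/4)\cdot\E\big|C_w(c)\setminus\pi_s(C_{ws}(c))\big|\approx0.$$
Summing over $c$, we get $\chi^{ws}_j=\chi^w_{\pi_s(j)}$ outside a set of $j$ of negligible expected size. By induction on the length of $w$, the same holds for the equation $\chi^w_j=\chi^1_{\pi_w(j)}$.

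Combining this with Claim~\ref{claim:fixed}, outside a set of $j$ of negligible expected size we have
$$\{w\in K:\pi_w(j)=j\}=\{w\in K:\chi^w_j=\chi^1_j\}\in\mathcal D.$$
We can therefore compute a rational $\delta>0$ for which the expected number of bad points is less than $\lambda n$. If $M$ does not halt, this contradicts Theorem~\ref{thm:sofic}. In that case every $W$ satisfies $\cost(W)\ge(P+\delta)n-2q\Delta$. Dividing the weights by $P$ and using Claim~\ref{claim:complete} proves the lemma, with $\rho=1+\delta/P$ and $\Lambda=2q\ell/P$.
\end{proof}

\subsection{Amplifying the gap}

\begin{lemma}\label{lemma:amplify}
In Lemma~\ref{lemma:base}, one can make $\rho$ larger than any given number.
\end{lemma}

We use two transformations. The first \emph{widens} a system by a factor $\nu$. The new state set is $\Omega^\nu$, and all maps are applied componentwise. This multiplies $\ell$ and $b$ by $\nu$ and preserves $\|\Pi\|$. It does not increase the price, since a scheme can be run in each of the $\nu$ layers with the same classes. It preserves $(\rho,\Lambda)$-soundness, as one sees by viewing $(\Omega^\nu)^n$ as $\Omega^{\nu n}$ and dividing by $\nu$.

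The second is the \emph{composition} $\Pi\circ\Pi'$. It is similar in spirit to the lexicographic products that amplify gaps in index coding~\cite{BKL11}. We mark the data of $\Pi'$ with primes. Let $\mathcal H$ be the set of all functions $h:\bits^b\to\bits^{\ell'}$.
\begin{itemize}
\item A state consists of $\omega\in\Omega$ and, for each slot $(i,\sigma)$ of $\Pi$ and each $h\in\mathcal H$, a state $\omega^{i,\sigma,h}\in\Omega'$ with $x'(\omega^{i,\sigma,h})=h(z_{i,\sigma}(\omega))$. Its input is $x(\omega)$.
\item The registers are the triples $(i,h,i')$, where $i'$ is a register of $\Pi'$. Such a register has weight $c_ic'_{i'}/|\mathcal H|$, and its slots are $z'_{i',\sigma'}(\omega^{i,\sigma,h})$ for all $\sigma$ and $\sigma'$.
\end{itemize}

\begin{claim}\label{claim:comp_price}
$\price(\Pi\circ\Pi')\le\price(\Pi)\cdot\price(\Pi')$.
\end{claim}
\begin{proof}
Take schemes of lengths $n$ and $n'$. By replacing the first with disjoint copies of itself, we may assume that $n'$ divides every $N_i$. For each $i$ and $h$, apply $h$ to the values of the $N_i$ classes, and feed the results to $N_i/n'$ copies of the second scheme. Give each position the state produced for its class. Then register $(i,h,i')$ has $N_iN'_{i'}/n'$ classes, so the prices multiply.
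\end{proof}

\begin{claim}\label{claim:comp_sound}
If $\Pi$ is $(\rho,\Lambda)$-sound and $\Pi'$ is $(\rho',\Lambda')$-sound, with $\rho',\Lambda'>0$, then $\Pi\circ\Pi'$ is $(\rho\rho'-\eta,\,\rho'\Lambda)$-sound, where
$$\eta=\|\Pi\|\left(\frac{\rho'(\ell'+1)}b+\frac{2\Lambda'}{\ell'}\right).$$
\end{claim}
\begin{proof}
Take a random sequence of $n$ composed states, and let $W\in\Omega^n$ be its outer part. For a register $i$ of $\Pi$, put $N=r_in$, and list $Z=Z_i(W)$ as $Z_1,\ldots,Z_N$. For each $h$, the inner states form a random $W^{i,h}\in(\Omega')^N$ with inputs $h(Z_1),\ldots,h(Z_N)$. The cost in $\Pi\circ\Pi'$ equals $\sum_ic_i\E_h\cost'(W^{i,h})$.

We treat $Z$ as a block source, as in~\cite{CG88}. Let $J$ be the random set of those $j$ for which the observed value of $Z_j$ has probability at most $2^{-\ell'}$ given $Z_{<j}$. Fewer than $2^{\ell'}$ values have larger probability, so $H(Z_j\mid Z_{<j})\le1+\ell'+b\Pr[j\in J]$. Summing over $j$,
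\begin{equation}\label{eq:light}
\E|J|\ge\frac{H(Z)-(\ell'+1)N}b.
\end{equation}

Let $Y^h_j=h(Z_j)$ if $j\in J$, and $Y^h_j=*$ otherwise. Fix $Z_{<j}$ and a value $z$ of conditional probability at most $2^{-\ell'}$. On average over $h$, the conditional probability that $Y^h_j=h(z)$ is at most $2\cdot2^{-\ell'}$. By Jensen's inequality, $\E_hH(Y^h_j\mid Z_{<j})\ge(\ell'-1)\Pr[j\in J]$. Since $Z_{<j}$ determines $Y^h_{<j}$, and $H(J)\le N$, we obtain
$$\E_hH(Y^h\mid J)\ge\ell'\E|J|-2N.$$

Neither conditioning on $J$ nor discarding the coordinates outside $J$ increases an entropy. Applying the soundness of $\Pi'$ for each value of $J$ therefore gives
$$\E_h\cost'(W^{i,h})\ge\rho'\E|J|-\Lambda'\left(\E|J|-\frac{\E_hH(Y^h\mid J)}{\ell'}\right)\ge\rho'\E|J|-\frac{2\Lambda'N}{\ell'}.$$
Substitute~\eqref{eq:light} and sum with the weights $c_i$. The cost in $\Pi\circ\Pi'$ is at least $\rho'\cost(W)-\eta n$, and the soundness of $\Pi$ finishes the proof.
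\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:amplify}]
Let $\Pi',\rho',\Lambda'$ be given by Lemma~\ref{lemma:base}. Start with $\Pi=\Pi'$, and repeatedly replace $\Pi$ by $\Pi\circ\Pi'$. Before each step, widen first $\Pi'$ and then $\Pi$ so that $\eta\le(\rho'-1)/2$. If $M$ halts, the price stays at most $1$. Otherwise, each step multiplies $\rho$ by at least $(1+\rho')/2$. All parameters are computed without knowing whether $M$ halts.
\end{proof}

\subsection{From sharing systems to games}

\begin{lemma}\label{lemma:game}
Given $\Pi$ and rationals $\kappa,\rho,\Lambda>0$, one can compute a free two-player game $G$ with the following properties. If $\price(\Pi)\le\kappa$, then $\aval(G)\ge2^{-4\kappa}$. If $\Pi$ is $(\rho,\Lambda)$-sound, then $\aval(G)\le2^{-\rho/4}$.
\end{lemma}

We first construct a graph on which entropy forces mutual information. The argument rests on the fact that random graphs are two-source extractors~\cite{CG88}.

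\begin{claim}\label{claim:graph}
Fix rationals $c,\eta>0$ and an integer $m\ge1$. For all $b$ above a computable threshold and all $b\le d\le b^2$, one can compute a bipartite graph $E\subseteq\bits^b\times(\bits^d)^m$, between strings and lists, with the following properties.
\begin{enumerate}
\item Every string is adjacent to at least a $2^{-2c}$ fraction of the lists.
\item If $(Z,B,Y)$ are jointly distributed, with $(Z,B)\in E$ and $Y$ an entry of $B$, then
$$I(Z;B)\ge c\left(\frac{H(Z)}b+\frac{H(Y)}d-1-\eta\right).$$
\end{enumerate}
\end{claim}
\begin{proof}
Choose rationals $\theta,\gamma>0$ with $2^{-2c}+\gamma\le\theta\le2^{-c}$ and $\log(1+2^c\gamma)\le c\eta/3$. Let $L=\lceil(b+md+2)/\gamma^2\rceil$. Include each edge independently with probability $\theta$. By Hoeffding's inequality, the first property fails with probability at most $2^b\exp(-2\gamma^22^{md})$. We also require that
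\begin{equation}\label{eq:disc}
|E\cap(A\times A')|-\theta|A||A'|\le\gamma L^2\qquad\text{whenever }|A|,|A'|\le L.
\end{equation}
There are at most $2^{(b+md+2)L}\le2^{\gamma^2L^2}$ such pairs, and each fails with probability at most $\exp(-2\gamma^2L^2)$. So for large $b$ a suitable $E$ exists, and we find it by exhaustive search.

Let $p$ and $p'$ be the laws of $Z$ and $B$, and let $Q=p\times p'$. Call a value \emph{light} if its probability is at most $1/L$, and let $\Gamma$ be the set of pairs of light values. Restricted to light values, each of $p$ and $p'$ is a convex combination of vectors $\mathbf 1_A/L$ with $|A|\le L$. Hence~\eqref{eq:disc} gives $Q(E\cap\Gamma)\le\theta Q(\Gamma)+\gamma$. By the variational formula for relative entropy,
$$I(Z;B)\ge c\Pr[(Z,B)\in\Gamma]-\log\big(Q(E\setminus\Gamma)+2^cQ(E\cap\Gamma)\big).$$
The argument of the logarithm is at most $1+2^c\gamma$, so the last term costs at most $c\eta/3$.

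Fewer than $L$ strings, and fewer than $L$ lists, are not light. Therefore
$$H(Z)\le1+\log L+b\Pr[Z\text{ is light}],\qquad H(Y)\le1+\log(mL)+d\Pr[B\text{ is light}].$$
As $\log(mL)=O(\log b)$, for large $b$ we get $\Pr[(Z,B)\in\Gamma]\ge H(Z)/b+H(Y)/d-1-2\eta/3$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:game}]
Number the registers $1,2,\ldots$. Put $m=\lceil\|\Pi\|/\kappa\rceil$ and $\eta=\rho/(4\|\Pi\|)$. Let $g=\lceil m\sum_ir_i/\eta\rceil$ and $d_i=g^{i-1}b$, so that
\begin{equation}\label{eq:scales}
m\sum_{i'<i}r_{i'}d_{i'}\le\eta d_i.
\end{equation}
Widening $\Pi$ does not change $m$, $\eta$, or $g$. Widen it until Claim~\ref{claim:graph} gives a graph $E_i$ for each pair $(c_i,d_i)$, and
\begin{equation}\label{eq:wide}
\frac\Lambda\ell+\frac2b\sum_ic_i\le1.
\end{equation}

In the game $G$, Alice receives a uniform $x\in\bits^\ell$ and answers with a state $\omega$. For each slot $(i,\sigma)$, Bob receives an independent uniform $y_{i,\sigma}\in\bits^{d_i}$ and answers with a list $B_{i,\sigma}\in(\bits^{d_i})^m$. The verifier accepts iff $x(\omega)=x$ and, for every slot, $y_{i,\sigma}$ is an entry of $B_{i,\sigma}$ and $(z_{i,\sigma}(\omega),B_{i,\sigma})\in E_i$.

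\smallskip\noindent\emph{Completeness.} Take a scheme of length $n$ and price $\kappa'$. Cut its classes into pieces of size at most $m$. This adds at most $r_in/m$ classes to register $i$, so the new price is at most $\kappa'+\kappa$. In $G^{\otimes n}$, Alice follows the scheme. For each class, Bob lists his questions at its positions, pads the list with random strings, and answers with this list throughout the class. The lists are uniform, independent of each other, and independent of Alice's questions. So the players win with probability at least $2^{-2(\kappa'+\kappa)n}$. Now let $\kappa'$ tend to $\price(\Pi)$.

\smallskip\noindent\emph{Soundness.} Fix a deterministic strategy that wins $G^{\otimes n}$ with probability $2^{-\Delta}$, and condition on winning. Let $X$ and $Y$ be the two players' questions, and let $W\in\Omega^n$ be Alice's answers. The pair $(X,Y)$ is exactly $\Delta$ bits short of full entropy. Hence $I(X;Y)\le\Delta$, and both $H(X)$ and $H(Y\mid X)$ are within $\Delta$ of their maxima.

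Let $Z_i$, $Y_i$, and $B_i$ collect Alice's strings, Bob's questions, and Bob's lists in register $i$. Order its $r_in$ positions $j$ arbitrarily. By the chain rule,
$$\Delta\ge\sum_iI(X;B_i\mid B_{<i})\ge\sum_i\sum_jI(Z_{i,j};B_{i,j}\mid B_{<i},Z_{i,<j}).$$
We apply Claim~\ref{claim:graph} to each conditional law. The resulting entropies satisfy
\begin{align*}
\sum_jH(Z_{i,j}\mid B_{<i},Z_{i,<j})&=H(Z_i\mid B_{<i})\ge H(Z_i)-\Delta,\\
\sum_jH(Y_{i,j}\mid B_{<i},Z_{i,<j})&\ge H(Y_i\mid X)-H(B_{<i})\ge r_ind_i-\Delta-\eta nd_i,
\end{align*}
where the last step uses~\eqref{eq:scales}. Since $d_i\ge b$, we obtain
$$\Delta\ge\cost(W)-\frac{2\Delta}b\sum_ic_i-2\eta\|\Pi\|n.$$
Soundness gives $\cost(W)\ge\rho n-\Lambda\Delta/\ell$. By~\eqref{eq:wide} and the choice of $\eta$, we conclude that $2\Delta\ge\rho n/2$.
\end{proof}

\subsection{Finishing the proof}

\paragraph{Proof of Theorem~\ref{thm:main}.} Choose a rational $\kappa>0$ with $2^{-4\kappa}>\beta$. Use Lemma~\ref{lemma:amplify} to get $\rho$ with $2^{-\kappa\rho/4}\le\alpha^2$. Multiply the weights by $\kappa$ and apply Lemma~\ref{lemma:game}. We obtain a free game $G_0$ with $\aval(G_0)>\beta$ if $M$ halts, and $\aval(G_0)\le\alpha^2$ otherwise.

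We can arrange that $\val(G_0)\le\alpha^2$ in both cases. Some free game has value at most $\alpha^2$ and asymptotic value above $\beta$, since otherwise computing $\val(G_0)$ would decide halting. Such a game can be found by searching over all games and all $n$. If $\val(G_0)>\alpha^2$, then $M$ halts, and we replace $G_0$ by this game.

Write $\alpha=N'/N$. In the game $G$, the players receive the questions of $G_0$ together with independent uniform $u,v\in\mathbb Z_N$, one each. They also have an extra answer $\bot$. The verifier accepts in exactly two cases:
\begin{itemize}
\item neither player answers $\bot$, and the verifier of $G_0$ accepts;
\item both players answer $\bot$, and $u+v\in\{0,\ldots,N'-1\}$.
\end{itemize}
Then $G$ is free, $\val(G)\ge\alpha$, and $\aval(G)\ge\aval(G_0)$. This proves the second item.

It remains to show that $\val(G^{\otimes n})\le\alpha^n$ whenever $\val(G_0^{\otimes m})\le\alpha^{2m}$ for all $m\le n$. This hypothesis always holds for $n=1$, and it holds for every $n$ if $M$ does not halt.

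Fix a strategy and a set $J\subseteq[n]$. Let $\xi$ and $\xi'$ be the two players' questions outside $J$. Let $p_J(\xi)$ be the probability, given $\xi$, that Alice answers $\bot$ exactly outside $J$, and define $p'_J(\xi')$ likewise for Bob. Given $\xi$ and $\xi'$, the probability that both do so and that they win all the coordinates in $J$ is at most
$$\min\big\{p_J(\xi)\,p'_J(\xi'),\;\alpha^{2|J|}\big\}\le\alpha^{|J|}\sqrt{p_J(\xi)\,p'_J(\xi')}.$$
Let $A(\xi,\xi')\in\bits$ indicate that $u_j+v_j\in\{0,\ldots,N'-1\}$ for all $j\notin J$. If either argument is fixed, $A$ has mean $\alpha^{n-|J|}$. Using the Cauchy--Schwarz inequality twice,
$$\Pr[\text{win}]\le\sum_J\alpha^{|J|}\E\Big[A\sqrt{p_Jp'_J}\Big]\le\alpha^n\sum_J\sqrt{\E[p_J]\E[p'_J]}\le\alpha^n,$$
because $\sum_J\E[p_J]=\sum_J\E[p'_J]=1$. \qed

\section{Proof of Theorem~\ref{thm:four}}

We shorten the answers with a PCP of proximity, in the following form.

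\begin{theorem}[\cite{BGHSV06,DR06}]\label{thm:pcpp}
There are constants $q$ and $\gamma>0$ with the following property. Given $\Phi\subseteq\bits^m$, one can compute a nonempty list of constraints, each on $q$ Boolean variables taken from the $m$ inputs and some auxiliary variables. Every member of $\Phi$ extends to an assignment satisfying all the constraints. Every assignment whose input part is at distance at least $m/12$ from all members of $\Phi$ violates at least a $\gamma$ fraction of them.
\end{theorem}

We may assume $\beta>1/64$. Let $G_0$, with predicate $V$, be the game from Theorem~\ref{thm:main} with $\alpha=1/64$. Let $\mathrm{Had}$ be a Hadamard code long enough to encode question pairs and answers. Apply Theorem~\ref{thm:pcpp} to
$$\Phi=\{(\mathrm{Had}(x,y),\mathrm{Had}(a),\mathrm{Had}(b)):V(x,y,a,b)=1\}.$$
The three blocks of input variables are \emph{owned} by the verifier, player 1, and player 2, respectively. Player 3 owns the auxiliary variables.

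\paragraph{The game $G$.} The verifier samples $(x,y)$ and an independent uniform constraint $c$. With probability $1/2$ it sets $v=\bot$, and otherwise $v$ is a uniform variable of $c$. Players 1, 2, and 3 receive $(x,v)$, $(y,v)$, and $(x,y,v)$, and answer one bit each. Player 4 receives $(x,y,c)$ and answers with $q$ bits. The verifier accepts iff these bits satisfy $c$ and, when $v\ne\bot$, they agree on $v$ with the bit of its owner. The verifier's own bit is read from $\mathrm{Had}(x,y)$.

Given a strategy for $G_0^{\otimes n}$, players 3 and 4 can compute the answers of both Alice and Bob. Hence $\aval(G)\ge\aval(G_0)$, and the next claim completes the proof. Its analysis uses Raz's dependency-breaking variables~\cite{Raz98,Hol09}, with $\bot$ as an anchor in the sense of~\cite{BVY17}.

\begin{claim}
There is an absolute constant $\delta>0$ such that $\aval(G_0)\le1/64$ implies $\aval(G)\le2^{-\delta}$.
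\end{claim}
\begin{proof}
Suppose that $n$ is large and a deterministic strategy wins $G^{\otimes n}$ with probability at least $2^{-\delta n}$. Let $R=(X,Y)$, $\mathbf c$, and $\mathbf v$ be the sampled vectors, and put $R^1=X$, $R^2=Y$, $R^3=R$. For each $j$, an independent fair coin decides whether to reveal $c_j$ or $v_j$. Let $D_j$ record the coin and the revealed value. Then $D$ is independent of $R$. Given $(R,D)$, the $n$ unrevealed values have a product law $Q_D$ that depends only on $D$.

From now on we condition on winning. The law of the unrevealed values given $(R,D)$ has expected relative entropy at most $\delta n$ with respect to $Q_D$. In particular,
$$I(\mathbf c;\mathbf v\mid R,D)\le\delta n,\qquad I(\mathbf v;R\mid D)\le\delta n.$$
For $i\le3$, let $e^i_j$ be player $i$'s bit in coordinate $j$ if $v_j$ is revealed and is owned by player $i$, and let $e^i_j=*$ otherwise. The vector $e^i$ is a function of $(R^i,D,\mathbf v)$. As it agrees with player 4, it is also a function of $(R,D,\mathbf c)$. The first bound above gives $H(e^i\mid R,D)\le\delta n$, and the second then gives $H(e^i\mid R^i,D)\le2\delta n$.

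Put $\eta=\sqrt\delta$, and expand these entropies by the chain rule in a random order. The expected terms are nonincreasing. So there is a set $J$ of size $\lfloor\eta n\rfloor$ such that $Z=(e^i_j)_{i\le3,\,j\in J}$ satisfies
\begin{equation}\label{eq:pin}
\E_{j\notin J}\sum_{i\le3}H(e^i_j\mid R^i,D,Z)\le6\eta.
\end{equation}
The variable $Z$ takes at most $27^{\eta n}$ values, so conditioning on it raises the relative entropy above to at most $6\eta n$.

Let $\Theta_j=(R,D_{-j},Z)$. For $j\notin J$, the $j$th coin is independent of $(\Theta_j,\mathbf c,\mathbf v)$. All estimates below are on average over $j\notin J$. By the chain rule and Pinsker's inequality, the following hold up to expected total variation distance $O(\sqrt\eta)$.
\begin{enumerate}
\item[(i)] Given $(\Theta_j,\mathbf c)$, the variable $v_j$ has the verifier's law of $v$ given $c=c_j$.
\item[(ii)] Given $(\Theta_j,v_j)$, the variable $c_j$ has the verifier's law of $c$ given $v=v_j$.
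\end{enumerate}
By (i), conditioning on $v_j=\bot$ changes the law of $(\Theta_j,c_j)$ by $O(\sqrt\eta)$. By (ii), under this conditioning $c_j$ is nearly uniform given $\Theta_j$. Hence $c_j$ is $O(\sqrt\eta)$-close to uniform given $\Theta_j$.

For $j\notin J$, define an assignment $A_j$ to all the variables. On the first block it is $\mathrm{Had}(X_j,Y_j)$. If player $i$ owns $v$, then $A_j(v)$ is the most likely value of $e^i_j$ given $R^i$, $D_{-j}$, $Z$, and the event that $D_j$ reveals $v_j=v$. (If these conditions have probability zero, take $A_j(v)=0$.) By~\eqref{eq:pin}, player 4 disagrees with $A_j$ on $v_j$ with probability $O(\eta)$.

Both $A_j$ and player 4's answer are determined by $(\Theta_j,\mathbf c)$. If $A_j$ violates $c_j$, the two disagree on some variable of $c_j$. By (i), $A_j$ therefore violates $c_j$ with probability $O(\sqrt\eta)$. Since $c_j$ is nearly uniform given $\Theta_j$, the expected fraction of all constraints violated by $A_j$ is $O(\sqrt\eta)$.

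Let $a_j$ and $b_j$ be the answers whose codewords are nearest to the second and third blocks of $A_j$. For $j\in J$ choose them arbitrarily. The code has relative distance $1/2$. So if $V(X_j,Y_j,a_j,b_j)=0$ for some $j\notin J$, then the input part of $A_j$ is at distance at least $m/12$ from $\Phi$, and $A_j$ violates a $\gamma$ fraction of the constraints. For small $\delta$, the expected number of coordinates on which $V$ fails is thus at most $n/4$. With probability at least $1/2$, these answers win at least half the coordinates.

Now $a_j$ depends only on $(X,D,Z)$, and $b_j$ only on $(Y,D,Z)$. In $G_0^{\otimes n}$, let Alice and Bob use shared randomness to sample $D$ from its unconditioned law and to guess $Z$. They win at least half the coordinates with probability at least $\frac12\,2^{-\delta n}27^{-\eta n}$, which exceeds $2^{-n}$ for small $\delta$ and large $n$. But a union bound over sets of coordinates shows that this probability is at most $2^n64^{-n/2}=4^{-n}$, a contradiction.
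\end{proof}

\section{Proof of Theorem~\ref{thm:unique}}

Let $G$ be the game from Theorem~\ref{thm:main} with $\alpha=\eps$ and $\beta=1/2$. By adding answers that always lose, assume that its answer sets $\mathcal A$ and $\mathcal B$ have sizes that are powers of two, and that $\kappa=1/(|\mathcal A||\mathcal B|)\le1/2$. Embed both sets in a vector space $L$ over $\mathbb F_2$ with $2/|L|\le\kappa\eps$, and extend the predicate $V$ by zero.

Identify the set $\mathcal A\times\mathcal B\times L$ with a field $\mathbb F_q$. For $r=(a_0,b_0,z)$, let $\pi_{x,y,r}$ be the permutation $a\mapsto a+z$ of $L$, followed by the swap of $a_0+z$ with $b_0$ if $V(x,y,a_0,b_0)=1$. Then $w(x,y,a,b)=\Pr_r[\pi_{x,y,r}(a)=b]$ satisfies
$$\kappa V\le w\le\kappa V+2/|L|\le\kappa(V+\eps).$$

In the unique game $G'$, the players receive $(x,u)$ and $(y,u')$, with $u,u'\in\mathbb F_q^d$ independent and uniform. They win iff $\pi_{x,y,\langle u,u'\rangle}(a)=b$. Each value of the inner product has probability at least $1/(2q)$, so $\aval(G')\ge\kappa\,\aval(G)/2$.

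For the converse, put $v=\kappa(\aval(G)+\eps)\in[\kappa\eps,1]$, and fix a strategy for $G'^{\otimes n}$. Let $w_j$ and $V_j$ be the values of $w$ and $V$ in coordinate $j$. Expanding $\prod_{j\in J}\kappa(V_j+\eps)$ shows that $\E\prod_{j\in J}w_j\le v^{|J|}$ for every $J\subseteq[n]$.

In each coordinate, expand the winning indicator in the additive characters of $r\in\mathbb F_q$. The constant coefficient is $w$, and the others have modulus at most $1$. Consider a term of the product with exactly $t$ nontrivial characters. Its expectation has modulus at most $v^{n-t}$. It also has modulus at most $|L|^{2n}q^{-dt/2}$. To see this, fix the questions of $G$, split into rectangles according to the answers, and apply Lindsey's lemma. Take the geometric mean of these two bounds with weights $1-\theta$ and $\theta$, and sum over all terms. This gives
$$\aval(G')\le v\left(\frac{|L|^2}v\right)^{\theta}\left(1+\frac{q^{1-\theta d/2}}v\right).$$
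Since $v\ge\kappa\eps$, we can compute $\theta>0$ and then $d$ so that the right side is at most $4v$.

Hence $\aval(G')\le8\kappa\eps$ if $M$ does not halt, and $\aval(G')\ge\kappa/4$ if it does. As $\eps$ can be arbitrarily small, this proves the first statement. For the second, add $k-2$ players who receive both questions and must repeat Bob's answer. The result is a projection game, and all its repeated values are unchanged. \qed

\begin{thebibliography}{99}
\small

\bibitem{ADFS04} N.~Alon, I.~Dinur, E.~Friedgut, and B.~Sudakov. Graph products, Fourier analysis and spectral techniques. \emph{Geom. Funct. Anal.}, 2004.

\bibitem{Amb26} A.~Ambainis. Optimal bounds on the classical value of the repeated CHSH game. arXiv:2608.16439.

\bibitem{BHHRRS08} B.~Barak, M.~Hardt, I.~Haviv, A.~Rao, O.~Regev, and D.~Steurer. Rounding parallel repetitions of unique games. \emph{FOCS}, 2008.

\bibitem{BVY17} M.~Bavarian, T.~Vidick, and H.~Yuen. Hardness amplification for entangled games via anchoring. \emph{STOC}, 2017.

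\bibitem{BGHSV06} E.~Ben-Sasson, O.~Goldreich, P.~Harsha, M.~Sudan, and S.~Vadhan. Robust PCPs of proximity, shorter PCPs, and applications to coding. \emph{SIAM J. Comput.}, 2006.

\bibitem{BBKLM24} A.~Bhangale, M.~Braverman, S.~Khot, Y.~P.~Liu, and D.~Minzer. Parallel repetition of $k$-player projection games. \emph{APPROX/RANDOM}, 2024.

\bibitem{BKL11} A.~Blasiak, R.~Kleinberg, and E.~Lubetzky. Lexicographic products and the power of non-linear network coding. \emph{FOCS}, 2011.

\bibitem{BCLV24} L.~Bowen, M.~Chapman, A.~Lubotzky, and T.~Vidick. The Aldous--Lyons conjecture I: Subgroup tests. arXiv:2408.00110.

\bibitem{BCV25} L.~Bowen, M.~Chapman, and T.~Vidick. The Aldous--Lyons conjecture II: Undecidability. arXiv:2501.00173.

\bibitem{BM26} M.~Braverman and D.~Minzer. Parallel repetition for $k$-player XOR games. arXiv:2610.30455.

\bibitem{CG88} B.~Chor and O.~Goldreich. Unbiased bits from sources of weak randomness and probabilistic communication complexity. \emph{SIAM J. Comput.}, 1988.

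\bibitem{DHVY17} I.~Dinur, P.~Harsha, R.~Venkat, and H.~Yuen. Multiplayer parallel repetition for expanding games. \emph{ITCS}, 2017.

\bibitem{DR06} I.~Dinur and O.~Reingold. Assignment testers: Towards a combinatorial proof of the PCP theorem. \emph{SIAM J. Comput.}, 2006.

\bibitem{DS14} I.~Dinur and D.~Steurer. Analytical approach to parallel repetition. \emph{STOC}, 2014.

\bibitem{Fei91} U.~Feige. On the success probability of the two provers in one-round proof systems. \emph{Structure in Complexity Theory}, 1991.

\bibitem{FL92} U.~Feige and L.~Lov\'asz. Two-prover one-round proof systems: Their power and their problems. \emph{STOC}, 1992.

\bibitem{FV02} U.~Feige and O.~Verbitsky. Error reduction by parallel repetition---a negative result. \emph{Combinatorica}, 2002.

\bibitem{For89} L.~Fortnow. \emph{Complexity-theoretic aspects of interactive proof systems}. PhD thesis, MIT, 1989.

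\bibitem{FKN02} E.~Friedgut, G.~Kalai, and A.~Naor. Boolean functions whose Fourier transform is concentrated on the first two levels. \emph{Adv. Appl. Math.}, 2002.

\bibitem{Gem26} Gemini. Exponential parallel repetition for all multiplayer games. \url{https://github.com/google/gemini-math}, 2026. Cited as described in~\cite{Mit26}.

\bibitem{Hol09} T.~Holenstein. Parallel repetition: Simplifications and the no-signaling case. \emph{Theory Comput.}, 2009.

\bibitem{JNVWY20} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright, and H.~Yuen. $\mathsf{MIP}^*=\mathsf{RE}$. arXiv:2001.04383.

\bibitem{Mar86} K.~Marton. A simple proof of the blowing-up lemma. \emph{IEEE Trans. Inform. Theory}, 1986.

\bibitem{Mit26} K.~Mittal. Exponential parallel repetition for all multiplayer games: An exposition. arXiv:2612.19512.

\bibitem{Rao11} A.~Rao. Parallel repetition in projection games and a concentration bound. \emph{SIAM J. Comput.}, 2011.

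\bibitem{Raz98} R.~Raz. A parallel repetition theorem. \emph{SIAM J. Comput.}, 1998.

\bibitem{GN26} The uncomputability of Gaussian network capacity. arXiv:2612.51166.

\bibitem{QC26} The uncomputability of quantum capacity. arXiv:2612.19998.

\bibitem{Ver96} O.~Verbitsky. Towards the parallel repetition conjecture. \emph{Theoret. Comput. Sci.}, 1996.

\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lemma:dictator}}

We may assume that $\tau$ is smaller than a suitable absolute constant. Let $\phi_i(T)=(4\cdot\mathbf 1_{i\in T}-1)/\sqrt3$. These variables are independent, and their first four moments are $0$, $1$, $2/\sqrt3$, and $7/3$. For $a\ne a'$, we have $\E[\phi_i(T^a)\phi_i(T^{a'})]=-1/3$.

Expand $f(T)=\E[\xi\mid T]$ in the products $\prod_{i\in J}\phi_i$. Let $\sigma^2$ be the variance of $\xi$, and let $W_1=\sum_i\hat f(\{i\})^2$. The Fourier weight of $f$ above level one is at most $\sigma^2-W_1$, so
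$$\tau=(4\E\xi-1)^2+4\sigma^2+12\sum_{J\ne\emptyset}\Big(-\frac13\Big)^{|J|}\hat f(J)^2\ge(4\E\xi-1)^2+3(\sigma^2-W_1).$$
Put $\tilde\xi=(4\xi-1)/\sqrt3$, $d_i=\E[\tilde\xi\phi_i]$, and $L=\sum_id_i\phi_i$. The inequality above gives $\|\tilde\xi-L\|_2=O(\sqrt\tau)$ and $\E\xi=1/4+O(\sqrt\tau)$. Consequently,
$$\sum_id_i^2\le\E\tilde\xi^2=1+O(\sqrt\tau),\qquad\E\tilde\xi^3=\frac2{\sqrt3}+O(\sqrt\tau).$$
Since $\E L^4\le3(\sum_id_i^2)^2=O(1)$, the Cauchy--Schwarz inequality yields
$$|\E\tilde\xi^3-\E L^3|\le\|\tilde\xi-L\|_2\,\|\tilde\xi^2+\tilde\xi L+L^2\|_2=O(\sqrt\tau).$$
But $\E L^3=\frac2{\sqrt3}\sum_id_i^3$. Hence $\sum_id_i^3\ge1-O(\sqrt\tau)$, and some $d_i$ is at least $1-O(\sqrt\tau)$. For this $i$,
$$\frac{16}3\Pr[\xi\ne\mathbf 1_{i\in T}]=\E(\tilde\xi-\phi_i)^2=\E\tilde\xi^2+1-2d_i=O(\sqrt\tau),$$
which proves the lemma. \qed

\end{document}
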